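\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{latexsym,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Random groups acting on Banach spaces of non-trivial type\\ (and why cotype is not enough)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study affine isometric actions of random groups in Gromov's density model. Let $X$ be any Banach space of non-trivial type, for instance any uniformly convex space. We prove that, at all densities close enough to $1/2$, with high probability every action on $X$ has a fixed point. In particular, some infinite hyperbolic group has the fixed point property for $X$. If the $n$-dimensional subspaces of $X$ are $O(n^\beta)$-Euclidean, any density above $1/4+\beta/2$ suffices.

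We also show that type cannot be traded for cotype. For each $q>2$, every finitely generated group acts properly on a space of cotype $q$, and one such space contains all separable metric spaces coarsely. This disproves a conjecture of Mendel and Naor on expanders.

The fixed point theorem is obtained by treating the relators as a sum of independent random matrices, the way Oliveira treated the edges of a random lift.
\end{abstract}

\section{Introduction}

Fix $m\geq 2$ and $0<d<1/2$. A \emph{random group at density $d$} is a group
$$\Gamma=\langle a_1,\dots,a_m\mid r_1,\dots,r_N\rangle,\qquad N=\lfloor(2m-1)^{d\ell}\rfloor,$$
whose relators are independent, uniformly distributed, cyclically reduced words of length $\ell$. ``With high probability'' will mean with probability tending to $1$ as $\ell\to\infty$. With high probability, $\Gamma$ is infinite, torsion-free and hyperbolic \cite{Gromov,Ollivier}. Given a real Banach space $X$, a group has \emph{property $(F_X)$} if each of its actions on $X$ by affine isometries has a fixed point \cite{BFGM}. For Hilbert space this is Kazhdan's property (T).

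Much is known when $X$ is close to a Hilbert space. Property (T) holds for $d>1/3$ \cite{Zuk,KK} and fails for $d<1/4$ \cite{Ashcroft}, and Oppenheim \cite{Opp26} has recently shown that $1/4$ is the threshold. There are fixed point theorems for random groups on $L^p$ spaces \cite{DM} and on Pisier's \emph{uniformly curved} spaces \cite{dLdlS,OppZuk,Opp26,OO}. Roughly speaking, these are the spaces in which an averaging operator of small Hilbert space norm automatically has small norm. They are all super-reflexive \cite{Pisier}.

A separate line of work concerns groups of higher rank, for which much larger classes of spaces can be handled. Lafforgue \cite{Lafforgue} proved that cocompact lattices in $SL_3(\mathbb{Q}_p)$ have $(F_X)$ for every $X$ of \emph{non-trivial type}. This class contains all uniformly convex spaces and some non-reflexive ones. No infinite hyperbolic group can match this, because each one acts properly on some $\ell^p$ \cite{Yu}.

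The problem we consider is whether random groups can match it one space at a time. To our knowledge, it was not even known whether each uniformly convex $X$ admits an infinite hyperbolic group with $(F_X)$. The route proposed for such spaces goes through Gromov's graph model \cite{NS}, and it requires expanders of large girth with respect to $X$; see \cite[Section 1.1]{MN}. We work directly in the density model instead.

Two conditions on $X$ will be used. Below, $\xi_1,\xi_2,\dots$ are independent uniform signs, $K\geq1$ is an integer, $0\le\beta<1/2$ and $C\geq1$.
\begin{itemize}
\item[$(B_K)$] $\E\|\sum_{j=1}^K\xi_jv_j\|\leq K/25$ for all $v_1,\dots,v_K$ in the unit ball of $X$.
\item[$(E_{\beta,C})$] Each subspace of $X$ of finite dimension $n$ carries a Euclidean norm $|\cdot|$ with $\|v\|\leq|v|\leq Cn^\beta\|v\|$.
\end{itemize}
Every space of non-trivial type satisfies $(B_K)$ for some $K$; see Section \ref{sec:banach}. Here is our main theorem.

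\begin{theorem}\label{thm:main}
Let $\Gamma$ be a random group at density $d<1/2$.
\begin{enumerate}
\item[(a)] If $d>\frac12-\frac1{4K+6}$, then with high probability $\Gamma$ has $(F_X)$ for all $X$ that satisfy $(B_K)$.
\item[(b)] If $d>\frac14+\frac\beta2$, then with high probability $\Gamma$ has $(F_X)$ for all $X$ that satisfy $(E_{\beta,C})$.
\end{enumerate}
\end{theorem}

The density in (a) depends on the space, and we do not obtain one density for all uniformly convex spaces. Part (b) does better under a stronger hypothesis, of a kind familiar from the study of higher rank groups \cite{dLdlS15}. A space of type $p$ and cotype $q$ satisfies it with $\beta=1/p-1/q$ \cite{TJ}. This exponent can be arbitrarily small for non-reflexive spaces \cite{PX}, which are never uniformly curved. The case $\beta=0$ is property (T) above density $1/4$. It is due to Oppenheim \cite{Opp26}, and we claim no novelty for it.

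\begin{corollary}\label{cor:hyp}
For each Banach space $X$ of non-trivial type there is a non-elementary hyperbolic group with $(F_X)$. There is also a finitely generated acylindrically hyperbolic group that has $(F_X)$ for all such $X$ simultaneously.
\end{corollary}

Non-trivial type is the natural limit for these statements. If $X$ has trivial type, then $\ell^1$ is finitely representable in $X$ \cite{MP}, and an infinite group $G$ has no fixed point on the affine hyperplane $\{f\in\ell^1(G):\sum f=1\}$. The orbits in that example are bounded, however. One might hope that bounded orbits are guaranteed under the weaker assumption of finite cotype, which $\ell^1$ satisfies. This is false for every infinite finitely generated group.

\begin{theorem}\label{thm:cotype}
Let $q>2$ and $0<\alpha<1-2/q$. For each metric space $(M,\rho)$ there are a Banach space $X$ of cotype $q$, an affine isometric action of ${\rm Isom}(M)$ on $X$, and an equivariant map $\phi:M\to X$ such that
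$$\|\phi(x)-\phi(y)\|=\rho(x,y)^\alpha\qquad(x,y\in M).$$
In particular, every finitely generated group acts properly by affine isometries on a space of cotype $q$.
\end{theorem}

Taking $M=\ell^\infty$ gives a single space $X$ of cotype $q$ that contains every separable metric space coarsely. Any connected $n$-vertex graph of bounded degree maps into this $X$ so that edges have length $1$ and most pairs of vertices are at distance $\Omega(\ln^\alpha n)$. Hence \emph{no} sequence of bounded-degree graphs of growing size satisfies a uniform $X$-valued Poincar\'e inequality. Mendel and Naor \cite[Section 1.1]{MN} conjectured that such a sequence exists for each space of finite cotype; see \cite{ADTT,BGLMPS} for recent accounts of these questions. The space $X$ is the Lipschitz-free space of $(M,\rho^\alpha)$, which Kalton \cite{Kalton} showed to have the Schur property. What is new is its cotype, and the proof is independent of the rest of the paper.

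Our approach to Theorem \ref{thm:main} is borrowed from Oliveira's paper on random lifts \cite{Lifts}. There the adjacency matrix of the lift is a sum of independent matrices, one for each edge, and its expectation averages over the fibres. The two are compared by means of the following inequality.

\begin{theorem}[{\cite[Corollary 7.1]{Freedman}, \cite[Theorem 1.2]{Lifts}}]\label{thm:conc}
Suppose $Z_1,\dots,Z_n$ are independent $D\times D$ Hermitian random matrices with $\E Z_i=0$ and $\|Z_i\|\leq M$ almost surely. Put $\sigma^2=\|\sum_i\E Z_i^2\|$. Then
$$\Prob\Big(\Big\|\sum_iZ_i\Big\|\geq u\Big)\leq 2D\exp\Big(-\frac{u^2}{8\sigma^2+4Mu}\Big)\qquad(u\geq0).$$
\end{theorem}

We use one matrix for each relator. It records a prefix $x$ and a suffix $y$ of one half of the relator, and the suffixes play the role of the fibre. If the sum is close to its expectation, then averaging over halves of relators is almost the same as averaging over all words, and this produces almost fixed points. For part (b), prefix and suffix have about the same length and Theorem \ref{thm:conc} is applied as in \cite{Lifts}. A Hilbert space estimate is not enough for part (a). There we make the suffixes short and pass to the $K$-th tensor power of the fibre: \emph{$K$ suffixes that follow the same prefix are jointly equidistributed}. The law of large numbers in $X$ then applies, as in Maurey's empirical method.

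Section \ref{sec:prelim} fixes notation. Section \ref{sec:halves} reduces $(F_X)$ to a sampling property of the relators. The theorems and the corollary are proved in Section \ref{sec:proofs}, and Section \ref{sec:open} contains an extension and some questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation}

Put $\lambda=2m-1$, $a=a_1$ and $b=a_2$. A \emph{letter} is a generator or the inverse of a generator, so there are $2m\geq4$ letters. $W_j$ is the set of reduced words of length $j$, and $W_j(c,c')$ consists of those with first letter $c$ and last letter $c'$. For $j\geq3$,
\begin{equation}\label{eq:count}
\lambda^{j-3}\leq|W_j(c,c')|\leq\lambda^j.
\end{equation}
Indeed, positions $2,\dots,j-2$ can each be filled in $\lambda$ ways, and position $j-1$ has to avoid at most two letters.

For a finite set $\Omega$, the canonical basis of $\R^\Omega$ is $(\e_\omega)_{\omega\in\Omega}$. The transpose of a matrix $A$ is $A^\dag$.

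\subsection{Banach spaces and actions}\label{sec:banach}

A space $X$ has \emph{type} $p\in(1,2]$ with constant $T$ if $\E\|\sum_j\xi_jv_j\|\leq T(\sum_j\|v_j\|^p)^{1/p}$ for all finite families $(v_j)$. It has \emph{cotype} $q\in[2,\infty)$ if $(\sum_j\|v_j\|^q)^{1/q}\leq T'\,\E\|\sum_j\xi_jv_j\|$ for some $T'$ and all finite families. ``Non-trivial type'' means type $p$ for some $p>1$. Clearly, type $p$ with constant $T$ implies $(B_K)$ for all $K\geq(25T)^{p/(p-1)}$.

We will need the Maurey--Pisier theorem \cite{MP} in the following form. Let $X$ be infinite-dimensional and let $q_X\in[2,\infty]$ be the infimum of its cotypes. Then $X$ contains $2$-isomorphic copies of $\ell_{q_X}^n$ for all $n$.

When $\Gamma$ acts on $X$ by affine isometries, words act through their images in $\Gamma$. We write $gv$ for the action and $\pi(g)$ for its linear part.

\subsection{Probability with matrices}

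Suppose that $M=1$ and $\sigma^2\leq\nu$ in Theorem \ref{thm:conc}, and let $0<L\leq\nu$. For $u=6\sqrt{\nu L}$ we have $8\sigma^2+4u\leq32\nu$, so
\begin{equation}\label{eq:conc}
\Prob\Big(\Big\|\sum_iZ_i\Big\|\geq6\sqrt{\nu L}\Big)\leq2De^{-L}.
\end{equation}

We record one special case. Let $\omega_1,\dots,\omega_n$ be independent and uniform in a finite set $\Omega$, and let $n_\omega$ be the number of $i$ with $\omega_i=\omega$. For every $L>0$, with probability at least $1-2|\Omega|e^{-L}$,
\begin{equation}\label{eq:emp}
\sum_{\omega\in\Omega}\Big|\frac{n_\omega}n-\frac1{|\Omega|}\Big|\leq6\sqrt{\frac{|\Omega|L}n}.
\end{equation}
If $L\leq n/|\Omega|$, this is \eqref{eq:conc} for $Z_i=\e_{\omega_i}\e_{\omega_i}^\dag-I/|\Omega|$ and $\nu=n/|\Omega|$. Otherwise the right side exceeds $2$. [These matrices commute, so here a scalar inequality would also do.]

\section{Halves of relators}\label{sec:halves}

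This section is deterministic: $r_1,\dots,r_N$ are arbitrary cyclically reduced words of length $\ell$, and $\Gamma$ is the group they define.

\subsection{Cutting a relator}

Fix integers $h\geq1$ and $k,t,t'\geq3$ such that
\begin{equation}\label{eq:lengths}
h+2k+t+t'=\ell\qquad\text{and}\qquad t+k\text{ is even}.
\end{equation}
For each letter $c$, define the sets of prefixes and suffixes
$$P_c=W_t(c,a),\qquad P'_c=W_{t'}(c,a),\qquad Q=W_k(a,a),\qquad Q'=W_k(a,b).$$
Let $s\in W_h$ and let $c,c'$ be letters. Call $(s,c,c')$ \emph{admissible} if $s$ does not end with $c^{-1}$ and does not begin with $c'$. In that case each word
\begin{equation}\label{eq:form}
s\,x\,y\,(x'y')^{-1},\qquad(x,y,x',y')\in P_c\times Q\times P'_{c'}\times Q',
\end{equation}
is cyclically reduced of length $\ell$, and different quadruples give different words.

Let $n=n(s,c,c')$ be the number of relators of the form \eqref{eq:form}, counted with multiplicity. They give two lists, $(x_i,y_i)_{i\leq n}$ and $(x'_i,y'_i)_{i\leq n}$, which we call the \emph{halves} of the triple. In $\Gamma$ we have
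\begin{equation}\label{eq:rel}
s\,x_iy_i=x'_iy'_i\qquad(1\leq i\leq n).
\end{equation}

\subsection{Samplers and fixed points}

Let $P,Q$ be finite sets and let $(x_i,y_i)_{i\leq n}$ be a non-empty list in $P\times Q$. Write $n_x$ for the number of $i$ with $x_i=x$. The list is an \emph{$(\eps,\theta)$-sampler for $X$} if
\begin{equation}\label{eq:S1}
\sum_{x\in P}\Big|\frac{n_x}n-\frac1{|P|}\Big|\leq\theta
\end{equation}
and, for each $f:Q\to X$ with $\sum_yf(y)=0$,
\begin{equation}\label{eq:S2}
\frac1n\sum_{x\in P}\Big\|\sum_{i:\,x_i=x}f(y_i)\Big\|\leq\eps\,\diam f(Q).
\end{equation}
Such an $f$ satisfies $\|f(y)\|\leq\diam f(Q)$ for all $y$. In particular, \eqref{eq:S2} always holds with $\eps=1$.

\begin{proposition}\label{prop:crit}
Put $\kappa=1$ if $k=h$, and $\kappa=\ell$ otherwise. Assume that both halves of every admissible triple are $(\eps,\theta)$-samplers for $X$, where $\eps\kappa+\theta\ell\leq1/24$. Then $\Gamma$ has $(F_X)$.
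\end{proposition}

\begin{proof}
Fix an action. We measure how far $v\in X$ is from being fixed by
$$\Delta(v)=\diam\{sv:s\in W_h\}.$$
For any letters $c_1,c_2$ there is $w\in W_{h-1}$ such that $wc_1$ and $wc_2$ are both reduced. Thus $\|c_1^{-1}c_2v-v\|=\|wc_2v-wc_1v\|\leq\Delta(v)$. Since $g\mapsto\|gv-v\|$ is subadditive,
\begin{equation}\label{eq:even}
\|gv-v\|\leq j\Delta(v)\quad\text{for every word $g$ of length }2j.
\end{equation}
It follows that $\|g_1v-g_2v\|\leq j\Delta(v)$ whenever $g_1,g_2$ both have length $j$. In particular, the sets $Qv$ and $Q'v$ have diameter at most $\kappa\Delta(v)$. [If $k=h$, this is just the definition of $\Delta$.]

Given $v$, define for each letter $c$
$$v_c=\frac1{|P_c||Q|}\sum_{x\in P_c,\,y\in Q}xyv,\qquad v'_c=\frac1{|P'_c||Q'|}\sum_{x'\in P'_c,\,y'\in Q'}x'y'v.$$
We will show that $\Delta(v_a)\leq\Delta(v)/2$.

Fix an admissible triple $(s,c,c')$. Let $\bar v$ be the average of $yv$ over $y\in Q$, and put $f(y)=yv-\bar v$. Then $xyv=x\bar v+\pi(x)f(y)$, so
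$$\frac1n\sum_ix_iy_iv-v_c=\sum_{x\in P_c}\Big(\frac{n_x}n-\frac1{|P_c|}\Big)x\bar v+\frac1n\sum_{x\in P_c}\pi(x)\sum_{i:\,x_i=x}f(y_i).$$
In the first sum the coefficients add up to $0$, and the points $x\bar v$ are within $(t+k)\Delta(v)\leq\ell\Delta(v)$ of each other. By \eqref{eq:S1}, its norm is at most $\theta\ell\Delta(v)$. Each $\pi(x)$ is an isometry, so by \eqref{eq:S2} the second term has norm at most $\eps\kappa\Delta(v)$. The same reasoning applies to the other half. Hence
$$\Big\|\frac1n\sum_ix_iy_iv-v_c\Big\|\leq\frac{\Delta(v)}{24},\qquad\Big\|\frac1n\sum_ix'_iy'_iv-v'_{c'}\Big\|\leq\frac{\Delta(v)}{24}.$$
By \eqref{eq:rel}, the affine isometry $s$ maps the first of these averages to the second. Writing $\eta=\Delta(v)/12$, we obtain
\begin{equation}\label{eq:key}
\|sv_c-v'_{c'}\|\leq\eta\quad\text{for every admissible }(s,c,c').
\end{equation}

For any letter $c$ there are $s$ and $c'$ such that $(s,c,c')$ and $(s,a,c')$ are both admissible. Therefore $\|v_c-v_a\|\leq2\eta$. Now take $s_1,s_2\in W_h$. Choose $c'$ different from their first letters, and choose $c_1,c_2$ so that each $(s_j,c_j,c')$ is admissible. Then
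$$\|s_jv_a-v'_{c'}\|\leq\|v_a-v_{c_j}\|+\|s_jv_{c_j}-v'_{c'}\|\leq3\eta\qquad(j=1,2).$$
This gives $\Delta(v_a)\leq6\eta=\Delta(v)/2$, as claimed.

Because $t+k$ is even, \eqref{eq:even} also gives $\|v_a-v\|\leq\ell\Delta(v)$. Iterating the map $v\mapsto v_a$ therefore produces a Cauchy sequence. Its limit $z$ has $\Delta(z)=0$, so $z$ is fixed by all words of even length. The orbit of $z$ is then $\{z,az\}$, and $(z+az)/2$ is a fixed point.
\end{proof}

\section{Main proofs}\label{sec:proofs}

By Proposition \ref{prop:crit}, Theorem \ref{thm:main} is a statement about random lists. We begin by showing that such lists are good samplers.

\subsection{Concentration for random lists}

\begin{proposition}\label{prop:sample}
Let $(x_i,y_i)_{i\leq n}$ be independent and uniform in $P\times Q$, and let $L>0$.
\begin{enumerate}
\item[(i)] With probability at least $1-2(|P|+|Q|)e^{-L}$, inequality \eqref{eq:S2} holds in all spaces satisfying $(E_{\beta,C})$, with
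$$\eps=6C|Q|^\beta\sqrt{\frac{\max\{|P|,|Q|\}\,L}n}.$$
\item[(ii)] Assume $n\geq2K|P|$. With probability at least $1-2|Q|^Ke^{-L}$, inequality \eqref{eq:S2} holds in all spaces satisfying $(B_K)$, with
$$\eps=\frac1{25}+\frac{K|P|}n+6\sqrt{\frac{2K|Q|^KL}n}.$$
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $\Pi$ be the $Q\times Q$ matrix whose entries all equal $1/|Q|$. Define
$$A_i=\e_{x_i}\e_{y_i}^\dag(I-\Pi),\qquad A=\sum_iA_i,\qquad Z_i=\begin{pmatrix}0&A_i\\A_i^\dag&0\end{pmatrix}.$$
The $Z_i$ are independent and symmetric, with $\|Z_i\|\leq1$. They have mean zero because $y_i$ is uniform and independent of $x_i$. The matrix $\E Z_i^2$ is block diagonal, with blocks
$$\E A_iA_i^\dag=\Big(1-\frac1{|Q|}\Big)\frac I{|P|},\qquad\E A_i^\dag A_i=\frac{I-\Pi}{|Q|}.$$
Thus $\sigma^2\leq\nu:=n/\min\{|P|,|Q|\}$. If $L>\nu$, then $\eps\geq1$ and there is nothing to prove. Otherwise \eqref{eq:conc} gives $\|A\|\leq6\sqrt{\nu L}$ with the stated probability.

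On this event, take $f:Q\to X$ with zero sum. Then $(Af)(x)=\sum_{i:\,x_i=x}f(y_i)$. The span of $f(Q)$ has dimension at most $|Q|$; let $|\cdot|$ be the Euclidean norm on it given by $(E_{\beta,C})$. We have
\begin{align*}
\sum_x\|(Af)(x)\|&\leq\sqrt{|P|}\Big(\sum_x|(Af)(x)|^2\Big)^{1/2}\leq\sqrt{|P|}\,\|A\|\Big(\sum_y|f(y)|^2\Big)^{1/2}\\
&\leq\sqrt{|P||Q|}\,\|A\|\,C|Q|^\beta\diam f(Q).
\end{align*}
Dividing by $n$ proves (i).

(ii) Condition on $x_1,\dots,x_n$. For each $x$, split $\{i:x_i=x\}$ into blocks of size $K$, leaving fewer than $K$ indices over. At most $K|P|$ indices are left over in all, so the number $n'$ of blocks satisfies $n/(2K)\leq n'\leq n/K$. The $K$-tuples of suffixes carried by the blocks are independent and uniform in $Q^K$. Apply \eqref{eq:emp} with $\Omega=Q^K$, that is, in the tensor power $(\R^Q)^{\otimes K}$. With the stated probability, the empirical law of these tuples is within $6\sqrt{2K|Q|^KL/n}$ of the uniform law in $\ell^1$.

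This event does not depend on $X$ or $f$. On it, take $f:Q\to X$ with zero sum, normalized so that $\diam f(Q)\leq1$, and let
$$F(z_1,\dots,z_K)=\Big\|\frac1K\sum_{j=1}^Kf(z_j)\Big\|\in[0,1]\qquad(z_j\in Q).$$
All indices in a block share the same prefix. By the triangle inequality, the left side of \eqref{eq:S2} is at most $K|P|/n$ plus the average of $F$ over the blocks. That average exceeds the mean of $F$ on $Q^K$ by at most $6\sqrt{2K|Q|^KL/n}$.

To bound this mean, let $z_j,z'_j$ be independent and uniform in $Q$. Jensen's inequality, symmetry and $(B_K)$ give
$$\E F\leq\frac1K\E\Big\|\sum_j\big(f(z_j)-f(z'_j)\big)\Big\|=\frac1K\E\Big\|\sum_j\xi_j\big(f(z_j)-f(z'_j)\big)\Big\|\leq\frac1{25}.\qedhere$$
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Implicit constants may depend on $m,d,K,\beta,C$, but not on $\ell$. We first choose the lengths. In case (a), the hypothesis says that $(K+1)(1-2d)<d$. So we may fix $\tau$ with
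\begin{equation}\label{eq:tau}
1-2d<\tau<\frac d{K+1},
\end{equation}
and we take $h=k=\lfloor\tau\ell\rfloor$. In case (b) we take $h=1$ and $k=\lfloor\ell/4\rfloor$. In both cases, choose $t,t'$ within $1$ of $(\ell-h-2k)/2$ so that \eqref{eq:lengths} holds. For large $\ell$ we have $k,t,t'\geq3$.

There are at most $\lambda^{\ell+1}$ cyclically reduced words of length $\ell$. By \eqref{eq:count}, at least $\lambda^{\ell-h-12}$ of them have the form \eqref{eq:form} for a given admissible triple. Thus $n(s,c,c')$ is binomial with mean at least $N\lambda^{-h-13}$, which is exponentially large in $\ell$. There are $O(\lambda^\ell)$ triples. By Chernoff's bound, with high probability all of them satisfy
\begin{equation}\label{eq:n}
n(s,c,c')\geq\tfrac12N\lambda^{-h-13}=\Omega(\lambda^{d\ell-h}).
\end{equation}

Fix a triple, and condition on the set of indices of the relators of the form \eqref{eq:form}. The quadruples $(x_i,y_i,x'_i,y'_i)$ are then independent and uniform in $P_c\times Q\times P'_{c'}\times Q'$. Hence \eqref{eq:emp} and Proposition \ref{prop:sample} apply to each half. We use them with $L=3\ell\ln\lambda$. All dimensions involved are at most $2\lambda^\ell$, so each application fails with probability at most $4\lambda^{-2\ell}$. By a union bound over the triples, with high probability all halves are $(\eps,\theta)$-samplers for all spaces in the relevant class, with the following parameters.

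\medskip\noindent\emph{Case (a).} Here $n=\Omega(\lambda^{(d-\tau)\ell})$. The sets of prefixes have size $O(\lambda^{(1-3\tau)\ell/2})$ and the sets of suffixes have size at most $\lambda^{\tau\ell}$. The two inequalities in \eqref{eq:tau} are equivalent to
$$\frac{1-3\tau}2<d-\tau\qquad\text{and}\qquad K\tau<d-\tau.$$
So the ratios $|P|/n$ and $|Q|^K/n$ are exponentially small in $\ell$, for both halves. In particular, $n\geq2K|P|$ for large $\ell$. We obtain $\theta\ell=o(1)$ from \eqref{eq:emp} and $\eps=1/25+o(1)$ from Proposition \ref{prop:sample}(ii). In this case $\kappa=1$.

\medskip\noindent\emph{Case (b).} Here $n=\Omega(\lambda^{d\ell})$, and all sets of prefixes and suffixes have size $O(\lambda^{\ell/4})$. By \eqref{eq:emp} and Proposition \ref{prop:sample}(i), we may take
$$\theta=O\big(\sqrt\ell\,\lambda^{(1/8-d/2)\ell}\big),\qquad\eps=O\big(\sqrt\ell\,\lambda^{(\beta/4+1/8-d/2)\ell}\big).$$
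Both are exponentially small, because $d>1/4+\beta/2$. In this case $\kappa\leq\ell$.

\medskip
Either way, $\eps\kappa+\theta\ell\leq1/24$ for large $\ell$, and Proposition \ref{prop:crit} completes the proof.
\end{proof}

\subsection{Proof of the corollary}

\begin{proof}[Proof of Corollary \ref{cor:hyp}]
Let $K\geq625$, so that $\R$ satisfies $(B_K)$. Choose $d<1/2$ as in Theorem \ref{thm:main}(a). For large $\ell$, some outcome $\Gamma_K$ is infinite, torsion-free and hyperbolic, and has $(F_X)$ for every $X$ satisfying $(B_K)$. It is not $\Z$, which acts on $\R$ by translations, so it is non-elementary. A space of non-trivial type satisfies $(B_K)$ for all large $K$, and the first assertion follows.

Non-elementary hyperbolic groups are acylindrically hyperbolic. Minasyan and Osin \cite{MO} proved that any countable family of countable acylindrically hyperbolic groups has a common quotient that is finitely generated and acylindrically hyperbolic. Apply this to $\{\Gamma_K\}_{K\geq625}$, as was done for $L^p$ spaces in \cite{MO}. Property $(F_X)$ passes to quotients, so we are done.
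\end{proof}

\subsection{Proof of the theorem on cotype}

We follow the usual dual route to cotype inequalities in $L^1$: construct a bounded random functional with prescribed linear part. The point is to do this one scale at a time, with an exact formula that also controls Lipschitz constants.

\begin{proof}[Proof of Theorem \ref{thm:cotype}]
Call $f$ \emph{H\"older} if $|f(x)-f(y)|\leq\rho(x,y)^\alpha$ for all $x,y$. For finitely supported $\mu:M\to\R$ with zero sum, put
$$\langle\mu,f\rangle=\sum_x\mu(x)f(x),\qquad\|\mu\|=\sup\{\langle\mu,f\rangle:f\text{ H\"older}\}.$$
Let $X$ be the completion. Since $\rho^\alpha$ is a metric, $\|\delta_x-\delta_y\|=\rho(x,y)^\alpha$. Fix $o\in M$ and put $\phi(x)=\delta_x-\delta_o$. The formula $g\mu=g_*\mu+\phi(go)$ defines an affine isometric action of ${\rm Isom}(M)$ for which $\phi$ is equivariant. When $M$ is a group with a word metric, the action of that group is proper.

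It remains to bound the cotype. Let $\gamma=(\gamma_1,\dots,\gamma_n)$ be a standard Gaussian vector. We will find $c_\alpha>0$ such that, for all $\mu_1,\dots,\mu_n\in X$,
\begin{equation}\label{eq:goal}
{\bf[Goal]}\qquad\Big(\E\Big\|\sum_i\gamma_i\mu_i\Big\|^2\Big)^{1/2}\geq c_\alpha\,n^{(1-\alpha)/2}\cdot\frac1n\sum_i\|\mu_i\|.
\end{equation}
This suffices. For the unit vector basis of $\ell_r^n$, the left side is $O(n^{1/r})$ if $2\leq r<\infty$ and $O(\sqrt{\ln n})$ if $r=\infty$. If $X$ is infinite-dimensional, the Maurey--Pisier theorem then forces $q_X\leq2/(1-\alpha)<q$. The finite-dimensional case is trivial.

By density, we may assume that the $\mu_i$ are finitely supported. H\"older functions extend from any subset to all of $M$ (McShane's theorem), so we may also assume that $M$ is finite. Choose H\"older functions $f_i$ with $\min f_i=0$ and $\langle\mu_i,f_i\rangle=\|\mu_i\|$.

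We first split $f_i$ into scales. For $j\in\Z$ let
$$f_{i,j}(x)=\min_{y\in M}\big(f_i(y)+2^{j(\alpha-1)}\rho(x,y)\big).$$
This function is $2^{j(\alpha-1)}$-Lipschitz with respect to $\rho$, and it is non-increasing in $j$. The inequality $\rho^\alpha\leq2^{j\alpha}+2^{j(\alpha-1)}\rho$ shows that $f_i-2^{j\alpha}\leq f_{i,j}\leq f_i$. Moreover, $f_{i,j}\to f_i$ as $j\to-\infty$ and $f_{i,j}\to0$ as $j\to+\infty$. Define $H_j:M\to\R^n$ by
$$H_j(x)_i=2^{-(j+1)\alpha}\big(f_{i,j}(x)-f_{i,j+1}(x)\big).$$
Then $H_j$ takes values in $[0,1]^n$, and
\begin{equation}\label{eq:scales}
\|H_j(x)-H_j(y)\|_\infty\leq2^{1-j}\rho(x,y),\qquad f_i(x)=\sum_{j\in\Z}2^{(j+1)\alpha}H_j(x)_i.
\end{equation}

Next, for $z\in[0,1]^n$ put
$$\Phi_\gamma(z)=\exp\Big(\frac{\|z\|_2^2}{2n}\Big)\sin\Big(\frac{\langle\gamma,z\rangle}{\sqrt n}\Big),\qquad\Lambda=1+\frac{\|\gamma\|_1}{\sqrt n}.$$
We have $\Phi_\gamma(0)=0$, $|\Phi_\gamma|\leq\sqrt e$ and $\|\nabla\Phi_\gamma\|_1\leq\sqrt e\,\Lambda$ on the cube. Gaussian integration by parts gives $\E[\gamma_i\sin\langle\gamma,w\rangle]=w_ie^{-\|w\|_2^2/2}$ for $w\in\R^n$, and so
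\begin{equation}\label{eq:linear}
\E[\gamma_i\Phi_\gamma(z)]=z_i/\sqrt n.
\end{equation}

Our random functional is
$$G_\gamma(x)=\sum_{j\in\Z}2^{(j+1)\alpha}\Phi_\gamma(H_j(x)).$$
By \eqref{eq:scales}, the sum of the absolute values of the terms is at most $\sqrt e\,\Lambda\sum_if_i(x)$. We may therefore integrate term by term, and \eqref{eq:linear} yields $\E[\gamma_iG_\gamma(x)]=f_i(x)/\sqrt n$. On the other hand, summing two geometric series,
$$|G_\gamma(x)-G_\gamma(y)|\leq2\sqrt e\sum_{j\in\Z}2^{(j+1)\alpha}\min\{1,2^{-j}\Lambda\rho(x,y)\}\leq C_\alpha\Lambda^\alpha\rho(x,y)^\alpha,$$
where $C_\alpha$ depends only on $\alpha$. Combining these two facts,
$$\frac1{\sqrt n}\sum_i\|\mu_i\|=\E\Big\langle\sum_i\gamma_i\mu_i,G_\gamma\Big\rangle\leq C_\alpha\,\E\Big[\Lambda^\alpha\Big\|\sum_i\gamma_i\mu_i\Big\|\Big].$$
Finally, $\E\Lambda^{2\alpha}\leq(\E\Lambda^2)^\alpha\leq(4n)^\alpha$. The Cauchy--Schwarz inequality now gives \eqref{eq:goal}.
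\end{proof}

\section{Extensions and open questions}\label{sec:open}

\emph{Uniformly Lipschitz actions.} Suppose an affine action on $X$ satisfies $\sup_g\|\pi(g)\|\leq R$. It is isometric for the equivalent norm $\sup_g\|\pi(g)v\|$. This renorming multiplies the type constant, and the constant in $(E_{\beta,C})$, by at most $R$. Theorem \ref{thm:main} thus covers such actions too. In part (a) one has to enlarge $K$, and in part (b) the density does not change. The acylindrically hyperbolic group of Corollary \ref{cor:hyp} has a fixed point in every uniformly Lipschitz affine action on a space of non-trivial type.

\medskip\noindent\emph{Sharpness of the densities.} For type $p$ with constant $T$, our proof works when $1/2-d$ is below a constant multiple of $(25T)^{-p/(p-1)}$. We have not shown that the density must approach $1/2$ as $T$ grows. Similarly, the bound $1/4+\beta/2$ is optimal for $\beta=0$ by \cite{Ashcroft}, but we have no matching lower bound for $\beta>0$.

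\medskip\noindent\emph{Cotype $2$.} Theorem \ref{thm:cotype} gives every cotype $q>2$, at the price of an exponent $\alpha$ that tends to $0$ as $q\to2$. Does every finitely generated group act properly on a space of cotype exactly $2$?

\end{document}
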